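\documentclass[12pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\RS}{\mathrm{RS}}
\newcommand{\PRS}{\mathrm{PRS}}
\newcommand{\PG}{\mathrm{PG}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\title{Deep holes and covering radius of Reed--Solomon codes via pairings of roots and involutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
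Let $q$ be a prime power and let $\RS_q(k)$ be the Reed--Solomon code of length $q$ and dimension $k$, where $k\ge2$ for odd $q$ and $k\ge3$ for even $q$. We prove the conjecture of Cheng and Murray that the deep holes of $\RS_q(k)$ are exactly the words of degree $k$, apart from the known exception for even $q$ and $k=q-3$. As a consequence we determine, for every $q$, the covering radius of the projective Reed--Solomon codes and the dimensions in which the normal rational curve is a complete arc. The proof rests on a linear identity obtained by pairing roots, and on a count of involutions of the projective line.
\end{abstract}

\section{Introduction}
Let $q$ be a power of a prime $p$ and let $\F_q$ be the finite field with $q$ elements. We identify a word of length $q$ with the polynomial $f\in\F_q[X]$ of degree less than $q$ whose values it lists. The \textit{Reed--Solomon code} $\RS_q(k)$ consists of the polynomials of degree less than $k$. Appending the coefficient of $X^{k-1}$ to each codeword gives the \textit{projective Reed--Solomon code} $\PRS_q(k)$ of length $q+1$. By interpolation, every word is within distance $q-k$ of $\RS_q(k)$. The words at distance exactly $q-k$ are called \textit{deep holes}, and every polynomial of degree $k$ is one. Deep holes have been studied in connection with the complexity of decoding~\cite{GV,CM}, subset sums~\cite{LW}, rational points on hypersurfaces~\cite{CM,CMP} and extensions of MDS codes~\cite{ZCL,Kaipa}.

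In 2007 Cheng and Murray~\cite{CM} conjectured that $\RS_q(k)$ has no other deep holes. Three cases must be set aside. For $k=1$ the deep holes are the permutation polynomials. For even $q$ and $k=2$ they correspond to ovals. For even $q$ and $k=q-3$ the polynomial $X^{q-2}$ is a deep hole; see~\cite{SR,Kaipa}.

An older problem lies behind this conjecture. For $2\le k\le q-2$ and $d=q-k$, the following statements are equivalent~\cite{Dur,Kaipa}:
\begin{itemize}
\item the covering radius of $\PRS_q(k)$ is $q-k$;
\item $\PRS_q(d+1)$ cannot be lengthened to an MDS code of length $q+2$;
\item the normal rational curve in $\PG(d,q)$ is a complete arc.
\end{itemize}
The last question goes back to the work of Segre in 1955~\cite{Segre2}. These statements have been conjectured to hold unless $q$ is even and $k\in\{2,q-2\}$; see~\cite{ZWK}. They are the case of the MDS conjecture that concerns Reed--Solomon codes themselves.

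Both conjectures are known for large $k$ and for small $k$. In 1986 Seroussi and Roth~\cite{SR} proved the second for $k\ge\lfloor(q-1)/2\rfloor$, and Kaipa~\cite{Kaipa} later derived the first in the same range. In 1992 Storme~\cite{Storme} used a probabilistic result of Kov\'acs~\cite{Kovacs} to prove the second for $k$ above a constant multiple of $\sqrt{q\log q}$. The constant was improved in~\cite{BDMP}. At the other end, the classification of long arcs gives both conjectures for $k$ up to the order of $\sqrt q$, or $\sqrt{pq}$ when $q$ is an odd nonsquare; see the survey~\cite{BL}. From Ball's theorem~\cite{Ball}, Zhuang, Cheng and Li~\cite{ZCL} deduced the Cheng--Murray conjecture for $2\le k<p$, and hence for prime fields. Words of small degree were treated in~\cite{CM,LW,CMP}. To our knowledge both conjectures have remained open in every characteristic.

In this paper we settle both. Our argument has some resemblance to the method by which Xia, Li, Zeng and Helleseth~\cite{XLZH} determined the correlation distribution of a Niho decimation. They ask which members of a family of self-conjugate-reciprocal polynomials have many roots on the unit circle of $\F_{q^2}$. They fix a small set of roots, arrange it in pairs by means of the cubic resolvent, and express symmetric conditions on $x,y$ through $x+y$ and $xy$. The unit circle is a projective line over $\F_q$, and a deep hole is a coset of polynomials none of which has $k+1$ roots, so the two questions are similar. Since our polynomial is unknown, no character sums can be evaluated. In their place we use Segre's lemma of tangents~\cite{Segre1}, in the interpolation form due to Ball~\cite{Ball}. Pairing $2k-2$ points then yields an identity that is \emph{linear} in the deep hole and does not require $k<p$. For larger $k$, the sum and product of two roots lead to involutions, which can be counted exactly. Our results are as follows.

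\begin{theorem}\label{thm:main}
Let $2\le k\le q-1$, and assume $k\ge3$ if $q$ is even. A polynomial $f\in\F_q[X]$ of degree less than $q$ is a deep hole of $\RS_q(k)$ if and only if one of the following holds:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\deg f=k$;
\item $q$ is even, $k=q-3$, and $f=aX^{q-2}+g$ with $a\ne0$ and $\deg g<k$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:radius}
Let $2\le k\le q-2$. The covering radius of $\PRS_q(k)$ is
\[
\begin{cases}
q-k+1,&\text{if $q$ is even and } k\in\{2,q-2\},\\
q-k,&\text{otherwise.}
\end{cases}
\]
Equivalently, for $2\le d\le q-2$ the normal rational curve in $\PG(d,q)$ is complete, except when $q$ is even and $d\in\{2,q-2\}$.
\end{theorem}

Section~\ref{sec:prelim} collects facts on divided differences and on sums and products of distinct elements. Section~\ref{sec:pair} derives the linear identity and applies it to small $k$. Section~\ref{sec:inv} attaches involutions to a deep hole and treats large $k$. Section~\ref{sec:proof} shows that the two ranges leave no gap and proves the theorems. Section~\ref{sec:concl} concludes the paper.

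\section{Preliminaries}\label{sec:prelim}
Throughout, $q\ge4$ and $\PP=\F_q\cup\{\infty\}$. For $q\le3$ the only case of Theorem~\ref{thm:main} is $k=q-1$, which is trivial.

\subsection{Divided differences over finite fields}
Let $B$ be a multiset of $n$ field elements or indeterminates, and put $P_B(X)=\prod_{b\in B}(X-b)$. For a polynomial $f$, let $I_B$ be the remainder of $f$ modulo $P_B$. The \textit{divided difference} $f[B]$ is the coefficient of $X^{n-1}$ in $I_B$. It is linear in $f$. We write $f[B,x]$, $f[B,B']$ and so on for unions of multisets. Let $h_i$ denote the complete homogeneous symmetric polynomial of degree $i$, with $h_i=0$ for $i<0$. The following rules are standard.

\begin{lemma}\label{lem:dd}
With the above notation, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If the elements of $B$ are distinct, then
\[
f[B]=\sum_{x\in B}\frac{f(x)}{\prod_{y\in B\setminus\{x\}}(x-y)},
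\]
and $f[B]=0$ if and only if $f$ agrees on $B$ with a polynomial of degree less than $n-1$.
\item $X^j[B]=h_{j-n+1}(B)$.
\item $f[B,x]-f[B,y]=(x-y)f[B,x,y]$ and $\bigl((X-y)f\bigr)[B,y]=f[B]$.
\item The polynomial $g(X)=f[B,X]$ satisfies $f=I_B+P_Bg$ and $g[B']=f[B,B']$.
\end{enumerate}
\end{lemma}

\subsection{Deep holes of Reed--Solomon codes}
By Lemma~\ref{lem:dd}(i), a polynomial $f$ of degree less than $q$ is a deep hole of $\RS_q(k)$ if and only if
\begin{equation}\label{eq:deep}
f[B]\ne0\quad\text{for every $(k+1)$-subset $B$ of }\F_q.
\end{equation}
This property is preserved by adding a codeword, by multiplying by a nonzero constant, and by the substitutions $X\mapsto aX+b$ with $a\ne0$. We shall quote one known case of Theorem~\ref{thm:main}, and only for the primes below $121$.

\begin{lemma}\cite{Ball,ZCL}\label{lem:prime}
If $q$ is an odd prime and $2\le k\le(q-3)/2$, then every deep hole of $\RS_q(k)$ has degree $k$.
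\end{lemma}

\subsection{Sums and products of distinct elements}
The next two lemmas are of a well-known kind; see Li and Wan~\cite{LW} for the first, and Roth and Lempel~\cite{RL} for the second. Short proofs are included in Appendix~A.

\begin{lemma}\label{lem:sum}
Let $H=\F_q$ or $H=\F_q^*$. Put $j_0=2$ for odd $q$ and $j_0=3$ for even $q$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $j_0\le j\le|H|-j_0$, then every element of $\F_q$ is a sum of $j$ distinct elements of $H$.
\item If $q$ is even and $j\in\{2,|H|-2\}$, then these sums are exactly the elements of $\F_q^*$.
\end{enumerate}
\end{lemma}

\begin{lemma}\label{lem:prod}
Let $q$ be odd and $(q+3)/4<k\le(q-1)/2$. If $H\subseteq\F_q^*$ and $|H|\ge(q+3)/2$, then every element of $\F_q^*$ is a product of $k$ distinct elements of $H$.
\end{lemma}

\section{Pairings of roots and a linear identity for deep holes}\label{sec:pair}
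In this section $k\ge2$ and $r=k-1$. Let $E$ be a $2r$-subset of $\F_q$. For $A\subseteq E$ put
\[
A^c=E\setminus A,\qquad \rho(A)=\prod_{a\in A}\prod_{y\in A^c}(a-y).
\]
For $x\in A^c$ we then have
\begin{equation}\label{eq:rho}
\frac{\rho(A)}{\rho(A\cup\{x\})}=\frac{(-1)^{|A|}P_A(x)}{\prod_{y\in A^c\setminus\{x\}}(x-y)}.
\end{equation}
When $|A|=r$, define
\begin{equation}\label{eq:Delta}
\Delta_f(A)=\sum_{y\in A^c}f[A,y]-\sum_{a\in A}f[A,a].
\end{equation}
In the second sum the node $a$ is repeated. Note that $\Delta_f(A)$ is linear in $f$.

\begin{proposition}\label{prop:key}
Let $f$ be a deep hole of $\RS_q(k)$. Then there is a function $\gamma$ on the $k$-subsets of $E$ such that, for every $r$-subset $A$ of $E$,
\begin{equation}\label{eq:key}
\frac{\Delta_f(A)}{\rho(A)}=\sum_{x\in A^c}\gamma(A\cup\{x\}).
\end{equation}
\end{proposition}

\begin{proof}
Fix $A$ and put $Y_x=f[A,x]$. For distinct $x,y\in\F_q\setminus A$, Lemma~\ref{lem:dd}(iii) and \eqref{eq:deep} give
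\begin{equation}\label{eq:Y}
Y_x-Y_y=(x-y)f[A,x,y]\ne0.
\end{equation}
Hence there is a monic polynomial $T$ of degree $r$ with
\begin{equation}\label{eq:T}
T(Y)\prod_{x\in\F_q\setminus A}(Y-Y_x)=Y^q-Y.
\end{equation}
We compute the divided difference of $T$ at the $r$ distinct nodes $Y_x$, $x\in A^c$, in two ways.

Comparing coefficients of $Y^{q-1}$ in \eqref{eq:T} shows that the coefficient of $Y^{r-1}$ in $T$ is $\sum_{x\in\F_q\setminus A}Y_x$. The polynomial $f[A,X]$ has degree at most $q-2$, so its values sum to zero over $\F_q$. This coefficient is therefore $-\sum_{a\in A}f[A,a]$. By Lemma~\ref{lem:dd}(ii), the divided difference equals $\Delta_f(A)$.

Next let $x\in A^c$ and $C=A\cup\{x\}$. Differentiating \eqref{eq:T} at $Y_x$ and using \eqref{eq:Y}, we get
\[
T(Y_x)\,\beta(C)\prod_{y\in\F_q\setminus C}(x-y)=-1,
\quad\text{where}\quad \beta(C)=\prod_{y\in\F_q\setminus C}f[C,y].
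\]
The product of $x-y$ over all $y\in\F_q\setminus\{x\}$ is $-1$, so $T(Y_x)=P_A(x)/\beta(C)$. Lemma~\ref{lem:dd}(i) and \eqref{eq:Y} now give
\[
\Delta_f(A)=\sum_{x\in A^c}\frac{P_A(x)}{\beta(C)\prod_{y\in C^c}\bigl((x-y)f[C,y]\bigr)}.
\]
By \eqref{eq:rho}, this is \eqref{eq:key} with
\[
\gamma(C)=\frac{(-1)^r}{\beta(C)\,\rho(C)\prod_{y\in C^c}f[C,y]},
\]
which depends on $C$ but not on the choice of $x\in C$.
\end{proof}

\begin{remark}
The roots of $T$ correspond to tangent hyperplanes of the arc defined by $f$, and the formula for $T(Y_x)$ is a form of the lemma of tangents. Interpolating tangent polynomials and eliminating unknowns indexed by subsets is the method of Ball~\cite{Ball}. It was developed further in~\cite{BDB,Chowdhury}, and alternating sums like the one in Proposition~\ref{prop:res} below occur in that line of work. The point here is to use one node fewer than is needed to determine $T$. The resulting term $\Delta_f(A)$ is linear in $f$, so eliminating $\gamma$ leaves linear conditions on $f$.
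\end{remark}

\subsection{Even characteristic}
In characteristic two a single summation eliminates $\gamma$.

\begin{proposition}\label{prop:even}
Let $q$ be even and $3\le k\le q/2$. Then every deep hole $f$ of $\RS_q(k)$ has degree $k$.
\end{proposition}

\begin{proof}
Let $F,G\subseteq\F_q$ be disjoint with $|F|=k$ and $|G|=k-2$, and take $E=F\cup G$. Add the identities \eqref{eq:key} for $A=G\cup\{x\}$, $x\in F$. Every term $\gamma(G\cup\{x,y\})$ occurs twice, so the total is zero. In characteristic two, $\Delta_f(G\cup\{x\})=\sum_{y\in E}f[G,x,y]$. Multiplying the total by $\rho(G)$ and using \eqref{eq:rho}, we obtain
\[
\sum_{y\in E}\ \sum_{x\in F}\frac{P_G(x)\,f[y,G,x]}{\prod_{x'\in F\setminus\{x\}}(x-x')}=0.
\]
The inner sum is the divided difference on $F$ of $P_G(X)f[y,G,X]$. By Lemma~\ref{lem:dd}(iv), this polynomial differs from $f[y,X]$ by one of degree less than $k-2$. Thus the inner sum is $f[F,y]$, and
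\begin{equation}\label{eq:even}
\sum_{y\in G}f[F,y]=\sum_{y\in F}f[F,y].
\end{equation}

Fix $F$, and let $y,y'$ be distinct elements outside $F$. Since $0\le k-3\le q-k-2$, there is a $(k-3)$-set $G_0$ disjoint from $F\cup\{y,y'\}$. Applying \eqref{eq:even} to $G_0\cup\{y\}$ and to $G_0\cup\{y'\}$ gives $f[F,y]=f[F,y']$. So $f[F,y]$ has a constant value $c$ outside $F$, and $c\ne0$ by \eqref{eq:deep}. By Lemma~\ref{lem:dd}(iv), $f$ agrees with $I_F+cP_F$ on all of $\F_q$. Hence $\deg f=k$.
\end{proof}

\subsection{Odd characteristic}
For odd $q$ we arrange the roots of $P_E$ in $r$ pairs $\{a_i,b_i\}$. Let $\ba=(a_1,\dots,a_r)$ and $\bb=(b_1,\dots,b_r)$. For $I\subseteq\{1,\dots,r\}$, let $\ba_I,\bb_I$ be the tuples obtained by exchanging $a_i$ and $b_i$ for all $i\in I$. Put $V(x_1,\dots,x_n)=\prod_{i<j}(x_i-x_j)$ and, in accordance with \eqref{eq:Delta},
\[
\Delta_f(\ba,\bb)=\sum_{i=1}^r\bigl(f[\ba,b_i]-f[\ba,a_i]\bigr).
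\]
We define the \textit{resolvent} of $f$ to be the following polynomial in $2r$ variables:
\[
R_f(\ba,\bb)=\sum_{I}V(\ba_I)V(\bb_I)\,\Delta_f(\ba_I,\bb_I).
\]

\begin{proposition}\label{prop:res}
Let $q$ be odd.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $f$ is a deep hole of $\RS_q(k)$, then $R_f$ vanishes at every point of $\F_q^{2r}$ with distinct coordinates.
\item If $f$ is any polynomial of degree $j>k$, then $R_f$ is a nonzero polynomial of degree at most $j-1$ in each variable.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Let $E$ be the set of coordinates, and let $A_I$ be the set of entries of $\ba_I$. A set $C=A_I\cup\{x\}$ with $x\in A_I^c$ contains exactly one whole pair $\{a_i,b_i\}$. It therefore arises from exactly two sets $I$, which differ only in $i$. By \eqref{eq:key},
\[
\sum_I(-1)^{|I|}\frac{\Delta_f(A_I)}{\rho(A_I)}=0.
\]
Moreover,
\[
V(\ba_I)V(\bb_I)\rho(A_I)=V(\ba_I,\bb_I)=(-1)^{|I|}V(\ba,\bb).
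\]
Multiplying the alternating sum by $V(\ba,\bb)$ thus gives $R_f(\ba,\bb)=0$.

(ii) The product $V(\ba_I)V(\bb_I)$ has degree $r-1$ in each variable, and $\Delta_f$ has total degree at most $j-r$. This gives the bound.

To see that $R_f\ne0$, set $b_i=a_i$ for $2\le i\le r$ and put $g(X)=f[a_2,\dots,a_r,X]$. The products $V(\ba_I)V(\bb_I)$ all become the same nonzero polynomial, and $R_f$ becomes
\[
2^{r-1}V(\ba)V(\bb)\bigl(2g[a_1,b_1]-g[a_1,a_1]-g[b_1,b_1]\bigr).
\]
As a polynomial in $X$, $g$ has degree $e=j-k+2\ge3$ and the same leading coefficient $c$ as $f$. The monomial $a_1^{e-2}b_1$ occurs in the last factor with coefficient $2c\ne0$.
\end{proof}

\begin{remark}
For $k=2$, part (i) says that $2f[a,b]=f'(a)+f'(b)$, which is a form of the relation behind Segre's theorem on ovals. For $k=3$ the weights $V(\ba_I)V(\bb_I)$ are differences of roots of the cubic resolvent of the quartic $P_E$, the resolvent used in~\cite{XLZH}. For instance,
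\[
(a_1-a_2)(b_1-b_2)=(a_1b_1+a_2b_2)-(a_1b_2+a_2b_1).
\]
\end{remark}

A deep hole might have degree close to $q$, and then the two parts of Proposition~\ref{prop:res} do not contradict each other. Linearity lets us pass to a polynomial of small degree. Let $J(k)$ be the least multiple of $q/p$ that exceeds $k$.

\begin{proposition}\label{prop:odd}
Let $q$ be odd and $k\ge2$. Suppose that $J(k)+2k\le q+3$, or that $(q,k)=(27,9)$. Then every deep hole of $\RS_q(k)$ has degree $k$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the $\F_q$-span of all deep holes. Suppose that $\mathcal S$ contains a polynomial of degree greater than $k$, and choose such a polynomial $g$ of least degree $j$.

By linearity and Proposition~\ref{prop:res}, the polynomial $V(\ba,\bb)R_g(\ba,\bb)$ is nonzero and vanishes on all of $\F_q^{2r}$. Its degree in some variable must therefore be at least $q$. That degree is at most $(2r-1)+(j-1)$, so
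\begin{equation}\label{eq:jlow}
j+2k\ge q+4.
\end{equation}

The space $\mathcal S$ is invariant under translations. For $u\in\mathcal S$ write $u(X+c)=\sum_{i=0}^{q-1}c^iu^{[i]}(X)$, where the $u^{[i]}$ are the Hasse derivatives. The Vandermonde matrix $(c^i)$, with $c\in\F_q$ and $0\le i<q$, is invertible. Hence every $u^{[i]}$ lies in $\mathcal S$.

Let $p^e$ be the largest power of $p$ dividing $j$. It divides $q/p$ because $j<q$. By Lucas' theorem $\binom{j}{p^e}\not\equiv0\pmod p$, so $g^{[p^e]}$ has degree $j-p^e$. The minimality of $j$ gives $j-p^e\le k$. Thus $j$ is the least multiple of $p^e$ exceeding $k$, and in particular $j\le J(k)$. If $J(k)+2k\le q+3$, this contradicts \eqref{eq:jlow}.

Now let $(q,k)=(27,9)$. The last paragraph gives $j\in\{10,12,18\}$, and \eqref{eq:jlow} forces $j=18$. So no element of $\mathcal S$ has degree in $\{10,\dots,17\}$. Take a deep hole $f$ with $\deg f>9$, so that $18\le\deg f\le26$. Since $f^{[9]}\in\mathcal S$ has degree $\deg f-9$, we get $\deg f=18$. For a primitive element $\theta$, the polynomial $f(\theta X)-\theta^{18}f(X)$ lies in $\mathcal S$ and has degree at most $17$, hence at most $9$. So $f$ has no terms of degree $10,\dots,17$. A translation removes the term of degree $9$, and it follows that $X^{18}$ is a deep hole. But if $B=-B$ and $|B|=10$, then $X^{18}[B]=h_9(B)=-h_9(B)$. This contradicts \eqref{eq:deep}.
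\end{proof}

\section{Involutions associated with a deep hole}\label{sec:inv}
In this section $f$ is a deep hole of $\RS_q(k)$, where $2\le k\le q-2$ and $k\ge3$ if $q$ is even. Put $\ell_z=X-z$ for $z\in\F_q$ and $\ell_\infty=1$. Up to scalars, these are all the nonzero polynomials of degree at most one.

\subsection{The sum and product of two roots}
Let $C$ be a $(k+2)$-subset of $\F_q$. The linear form $\ell\mapsto(\ell f)[C]$ on polynomials of degree at most one takes the nonzero value $f[C\setminus\{y\}]$ at $\ell_y$ for each $y\in C$. It therefore vanishes at $\ell_z$ for exactly one $z\in\PP$, and $z\notin C$. By Lemma~\ref{lem:dd}(i), $\ell_zf$ agrees on $C$ with a polynomial $g$ of degree at most $k$. Define
\[
H(C)=\{x\in\F_q:\ \ell_z(x)f(x)=g(x)\}\supseteq C.
\]
Since $f$ agrees on $C$ with no codeword, we have $g(z)\ne0$ if $z\ne\infty$, and $\deg g=k$ if $z=\infty$. In particular $z\notin H(C)$, and
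\begin{equation}\label{eq:full}
H(C)=\F_q\ \Longrightarrow\ \deg f=k.
\end{equation}

\begin{proposition}\label{prop:inv}
For each $x\in\F_q\setminus H(C)$ there is an element $\iota_x\in\PGL_2(q)$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\iota_x^2=1$, and $\iota_x\ne1$ if $q$ is odd;
\item $\iota_x(z)=x$;
\item $\iota_x$ does not exchange two distinct points of $C\cup\{x\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $D=C\cup\{x\}$ and consider the symmetric bilinear form $\langle\ell,\ell'\rangle=(\ell\ell'f)[D]$ on polynomials of degree at most one. With $m_i=(X^if)[D]$ we have
\[
\langle\ell_u,\ell_v\rangle=m_2-m_1(u+v)+m_0uv\qquad(u,v\in\F_q).
\]
By Lemma~\ref{lem:dd}(iii), $\langle\ell_x,\ell\rangle=(\ell f)[C]$. So the polynomials orthogonal to $\ell_x$ are exactly the multiples of $\ell_z$.

If the form were degenerate, its radical would thus contain $\ell_z$, giving $(\ell_zf)[D]=0$. Then $\ell_zf$ would agree on $D$ with a polynomial of degree at most $k+1$. That polynomial agrees with $g$ at the $k+2$ points of $C$, so it equals $g$. This contradicts $x\notin H(C)$.

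Hence the form is nondegenerate, and $\ell_u$ is orthogonal to $\ell_v$ exactly when
\[
v=\iota_x(u):=\frac{m_1u-m_2}{m_0u-m_1}.
\]
The matrix of $\iota_x$ has trace zero, which gives (i). Part (ii) holds because $\langle\ell_x,\ell_z\rangle=0$. For distinct $u,v\in D$ we have $\langle\ell_u,\ell_v\rangle=f[D\setminus\{u,v\}]\ne0$, which gives (iii).
\end{proof}

By (ii), the maps $\iota_x$ are pairwise distinct. To make use of this we bound $|H(C)|$.

\begin{lemma}\label{lem:H}
With the above notation, the following hold.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $z\ne\infty$ and $H(C)=\F_q\setminus\{z\}$, then $f$ is as in Theorem~\ref{thm:main}\textup{(ii)}.
\item If $q$ is odd, $(q+3)/4<k\le(q-1)/2$ and $\deg f\ne k$, then $|H(C)|\le(q+1)/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Here $k\le q-3$, since $z\notin C$. The polynomials in Theorem~\ref{thm:main}(ii) form a translation-invariant set, so we may assume $z=0$. After subtracting a codeword and scaling, $f(x)=1/x$ for all $x\ne0$. For a $k$-subset $S$ of $\F_q^*$ we have
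\[
I_S(X)=\frac1X\Bigl(1-\prod_{s\in S}(1-X/s)\Bigr),\qquad I_S(0)=\sum_{s\in S}\frac1s.
\]
As $f$ is a deep hole, $f(0)\ne I_S(0)$. Thus $f(0)$ is not a sum of $k$ distinct elements of $\F_q^*$. By Lemma~\ref{lem:sum}, $q$ is even, $k=q-3$ and $f(0)=0$. So $f=X^{q-2}$.

(ii) By \eqref{eq:full} and (i), there is an $x\in\F_q\setminus H(C)$ with $x\ne z$. Let $S$ be a $k$-subset of $H(C)$. The polynomial $g-\ell_zI_S$ has degree at most $k$ and vanishes on $S$, so it is a scalar multiple of $P_S$. The scalar is found by evaluating at $z$, or by comparing leading coefficients if $z=\infty$. This gives
\[
g(x)-\ell_z(x)I_S(x)=c\prod_{s\in S}\varphi(s),\qquad
\varphi(s)=\begin{cases}(x-s)/(z-s),&z\ne\infty,\\ x-s,&z=\infty,\end{cases}
\]
where $c\ne0$ does not depend on $S$. The map $\varphi$ is injective from $H(C)$ to $\F_q^*$. If $|H(C)|\ge(q+3)/2$, then by Lemma~\ref{lem:prod} we can choose $S$ so that the right-hand side equals the nonzero element $g(x)-\ell_z(x)f(x)$. Then $I_S(x)=f(x)$, and the codeword $I_S$ agrees with $f$ at $k+1$ points, a contradiction.
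\end{proof}

The next corollary is the theorem of Seroussi and Roth~\cite{SR} in the form given by Kaipa~\cite{Kaipa}. We include the short deduction.

\begin{corollary}\label{cor:half}
If $k\ge(q-1)/2$, then $f$ is as in Theorem~\ref{thm:main}\textup{(i)} or \textup{(ii)}.
\end{corollary}

\begin{proof}
An element of order two in $\PGL_2(q)$ has at most two fixed points, so it has at most $(q+3)/2<k+3$ orbits on $\PP$. By Proposition~\ref{prop:inv}(iii), $\iota_x=1$ for every $x\in\F_q\setminus H(C)$, and then $x=z$. Now apply \eqref{eq:full} or Lemma~\ref{lem:H}(i).
\end{proof}

\subsection{Counting involutions}
Let $q$ be odd. For $C\subseteq\PP$, let $N(C)$ be the number of elements of order two in $\PGL_2(q)$ that do not exchange two distinct points of $C$. Let $\mu_q(n)$ be the mean of $N(C)$ over all $n$-subsets of $\PP$. It is nonincreasing in $n$.

Averaging over subsets of a conic was used in~\cite{Kovacs,Storme} to find sets with $N(C)=0$. Because the maps $\iota_x$ are distinct, a much weaker condition suffices here. This is what allows us to reach the small fields.

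\begin{proposition}\label{prop:count}
Let $q$ be odd and $(q+3)/4<k\le(q-1)/2$. If $\mu_q(n)<(q-1)/2$ for some $n\le k+2$, then every deep hole of $\RS_q(k)$ has degree $k$.
\end{proposition}

\begin{proof}
Some $(k+2)$-subset $C$ of $\PP$ has $N(C)<(q-1)/2$. Since $N$ is invariant under $\PGL_2(q)$, we may assume $\infty\notin C$. A deep hole of degree different from $k$ would give
\[
N(C)\ge q-|H(C)|\ge(q-1)/2
\]
by Proposition~\ref{prop:inv} and Lemma~\ref{lem:H}(ii).
\end{proof}

\begin{lemma}\label{lem:mu}
For odd $q$ and $2\le n\le(q+1)/2$ we have $\mu_q(n)=\pi_q(n)\kappa_q(n)$, where
\[
\pi_q(n)=\prod_{i=0}^{n-1}\frac{q+1-2i}{q+1-i},\qquad
\kappa_q(n)=q^2+\frac{qn(n-1)}{2(q+3-2n)}.
\]
Moreover,
\begin{equation}\label{eq:jensen}
\pi_q(n)\le\left(\frac{q+1-(n-1)}{q+1-(n-1)/2}\right)^{n}.
\end{equation}
\end{lemma}

\begin{proof}
See Appendix B.
\end{proof}

\section{Determination of the deep holes and the covering radius}\label{sec:proof}

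\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Polynomials of degree $k$ satisfy \eqref{eq:deep}. If $q$ is even and $|B|=q-2$, then $X^{q-2}[B]=\sum_{b\in B}b\ne0$ by Lemma~\ref{lem:sum}(ii). So the polynomials in (ii) are deep holes as well.

For the converse, the case $k=q-1$ is trivial, and Corollary~\ref{cor:half} covers $(q-1)/2\le k\le q-2$. For even $q$, Proposition~\ref{prop:even} covers the remaining values of $k$. From now on let $q$ be odd and $2\le k\le(q-3)/2$.

\textit{Case 1:} $q\ge121$. Every odd prime satisfies $\lceil2p/7\rceil\le3p/7$. If $k<2q/7$, then
\[
J(k)\le\lceil2p/7\rceil\,q/p\le3q/7.
\]
Thus $J(k)+2k<q$, and Proposition~\ref{prop:odd} applies.

If $k\ge2q/7$, then $k>(q+3)/4$. Put $n=\lceil2q/7\rceil+2$, so that $n\le k+2$. From $n\le q/3$ we get $\kappa_q(n)\le7q^2/6$. From $n-1\ge2(q+1)/7$ and \eqref{eq:jensen} we get $\pi_q(n)\le(5/6)^n$. Also
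\[
(6/5)^n\ge(6/5)^{2q/7+2}>3q.
\]
Indeed, at $q=121$ the middle term exceeds $700$, and its ratio to $q$ increases for $q\ge121$. Hence $\mu_q(n)<7q/18<(q-1)/2$, and Proposition~\ref{prop:count} applies.

\textit{Case 2:} $q<121$. If $q$ is prime, we use Lemma~\ref{lem:prime}. Otherwise $q\in\{9,25,27,49,81\}$. The quantity $J(k)+2k$ increases with $k$, and it is at most $q+3$ for
\[
(q,k,J(k))=(9,3,6),\ (25,9,10),\ (27,8,9),\ (49,15,21),\ (81,26,27).
\]
So Proposition~\ref{prop:odd}, which includes $(q,k)=(27,9)$, settles $q=9$ and all $k<k_0$ in the table below. The columns $\pi_q(n)$, $\kappa_q(n)$ and $\mu_q(n)$ contain upper bounds from Lemma~\ref{lem:mu}. We evaluate the product $\pi_q(n)$ directly in the first three rows and use \eqref{eq:jensen} in the last.
\begin{center}
\begin{tabular}{|r|rr|rrr|r|}
\hline
$q$&$k_0$&$n=k_0+2$&$\pi_q(n)$&$\kappa_q(n)$&$\mu_q(n)$&$(q-1)/2$\\
\hline
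25&10&12&0.00552&1038&5.8&12\\
27&10&12&0.01226&1026&12.6&13\\
49&16&18&0.00699&2870&20.1&24\\
81&27&29&0.00126&7826&9.9&40\\
\hline
\end{tabular}
\end{center}
In each row $k_0>(q+3)/4$ and $\mu_q(n)<(q-1)/2$. Proposition~\ref{prop:count} therefore settles $k_0\le k\le(q-3)/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:radius}}
Kaipa~\cite{Kaipa} observed that the classification of deep holes determines the covering radius. We give the deduction in full.

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Write a word of length $q+1$ as $(f,c)$, with $\deg f<q$ and $c\in\F_q$. Its distance from $\PRS_q(k)$ is at most $q+1-k$. Equality holds if and only if $f$ is a deep hole of $\RS_q(k)$ and
\begin{equation}\label{eq:inf}
f[S]\ne c\quad\text{for every $k$-subset $S$ of }\F_q.
\end{equation}
The word $(X^k,0)$ has distance at least $q-k$, and $X^k[S]=\sum_{s\in S}s$. If $q$ is even and $k\in\{2,q-2\}$, this word satisfies \eqref{eq:inf} by Lemma~\ref{lem:sum}(ii). The covering radius is then $q+1-k$.

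In the other cases we show that no deep hole satisfies \eqref{eq:inf}. By Theorem~\ref{thm:main}, after subtracting a codeword and scaling, there are two possibilities. If $f=X^k$, then $f[S]$ takes every value by Lemma~\ref{lem:sum}(i). Otherwise $q\ge8$ is even, $k=q-3$ and $f=X^{q-2}$. Since $\prod_{x\in\F_q}(1-xT)=1-T^{q-1}$, we have
\[
f[S]=h_2(S)=x_1x_2+x_1x_3+x_2x_3,\quad\text{where }\F_q\setminus S=\{x_1,x_2,x_3\}.
\]
Let $u,v$ range over distinct nonzero elements. The triples $\{0,u,v\}$ give every nonzero value, and $\{u^{-1},v^{-1},(u+v)^{-1}\}$ gives zero. So \eqref{eq:inf} fails, and the covering radius is $q-k$.

Finally, let $d=q-k$. The code $\PRS_q(k)$ has a parity-check matrix whose columns are the points of the normal rational curve in $\PG(d,q)$. Its covering radius is at most $d$ exactly when every point lies in a hyperplane spanned by $d$ points of the curve, that is, when the curve is complete.
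\end{proof}

We close by returning to the setting of~\cite{XLZH}. Let $U=\{u\in\F_{q^2}:u^{q+1}=1\}$. Let $\mathcal P_d$ be the $\F_q$-space of self-conjugate-reciprocal polynomials $\sum_{i=0}^dc_ix^i\in\F_{q^2}[x]$, defined by $c_{d-i}=c_i^q$ for all $i$.

\begin{corollary}
Let $2\le d\le q-2$, with $d\notin\{2,q-2\}$ if $q$ is even. Then every hyperplane of $\mathcal P_d$ contains a polynomial of degree $d$ with $d$ distinct roots in $U$.
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:radius}, every linear functional on binary forms of degree $d$ over $\F_q$ vanishes on a product of $d$ pairwise nonproportional linear forms. Fix $\theta\in\F_{q^2}\setminus\F_q$. The map $F\mapsto F(\theta x+\theta^q,x+1)$ from these forms to $\mathcal P_d$ is linear and injective. Both spaces have dimension $d+1$, so it is an isomorphism. The substitution sends nonproportional linear forms to polynomials $cx+c^q$ with distinct roots $-c^{q-1}\in U$.
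\end{proof}

\section{Conclusion}\label{sec:concl}
We have obtained two results. The first is the classification of the deep holes of $\RS_q(k)$ conjectured by Cheng and Murray. The second is the covering radius of $\PRS_q(k)$, and with it the completeness of the normal rational curve, over every finite field. The main step is the identity \eqref{eq:key}, which turns the nonvanishing conditions \eqref{eq:deep} into linear equations once the roots are paired. Our argument uses that the arc defined by a deep hole projects onto part of a normal rational curve, so it does not prove the MDS conjecture. It would be interesting to extend it to the evaluation set $\F_q^*$, considered by Wu and Hong~\cite{WH}, and to the classification of the deep holes of $\PRS_q(k)$ studied in~\cite{ZWK}.

\section{Appendices}

\subsection{Appendix A.}
\noindent\textbf{Proof of Lemma~\ref{lem:sum}.}
The elements of $H$ sum to zero, so we may replace $j$ by $|H|-j$. For (i), assume $j\le\lfloor q/2\rfloor$ and let $c\in\F_q$. Choose $j-2$ distinct elements of $H$, with sum $s$. If $q$ is even, then $j-2\ge1$ and we can arrange $s\ne c$. There are $\lfloor q/2\rfloor$ disjoint pairs of distinct elements of $\F_q$ with sum $c-s$. At most $j-1$ of them contain $0$ or a chosen element, so one pair remains. This proves (i).

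For (ii), assume $j=2$. Two distinct elements have nonzero sum. Each $c\ne0$ is the sum of $q/2\ge2$ disjoint pairs, and one of these avoids $0$. \hfill$\square$

\medskip
\noindent\textbf{Proof of Lemma~\ref{lem:prod}.}
We may assume $|H|=h=(q+3)/2$, so that $q-1=2h-4$. By passing to complements in $H$, it suffices to treat products of $j=h-k$ distinct elements, where $2\le j\le(h-1)/2$.

Each $c\in\F_q^*$ has at least $2h-(q-1)=4$ representations $c=uv$ with $(u,v)\in H^2$, and at most two of them have $u=v$. It follows that $c$ has at least $4h$ representations $c=uvw$ with $(u,v,w)\in H^3$, and at most $3h$ of them have a repeated entry. So $c$ is a product of two distinct elements of $H$, and also of three.

For general $j$, take $i\in\{2,3\}$ with $i\equiv j\pmod2$. By averaging, some $c_0$ is the product of at least
\[
\frac{h(h-1)}{4(h-2)}>\frac{h+1}{4}\ge\frac{j+1}{2}
\]
unordered pairs of distinct elements of $H$. These pairs are disjoint, and there are at least $(j+i)/2$ of them. Write $c\,c_0^{-(j-i)/2}$ as a product of $i$ distinct elements of $H$. They meet at most $i$ of the pairs. Adjoining $(j-i)/2$ of the other pairs gives $j$ distinct elements with product $c$. \hfill$\square$

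\subsection{Appendix B.}
\noindent\textbf{Proof of Lemma~\ref{lem:mu}.}
Put $M=(q+1)/2$. The group $\PGL_2(q)$ has $q^2$ elements of order two. Of these, $\binom{q+1}{2}=qM$ have two fixed points on $\PP$, and the others have none.

For an involution without fixed points, $2^n\binom Mn$ of the $n$-subsets contain no exchanged pair. For one with two fixed points, the same number counts those subsets that contain no exchanged pair and at most one fixed point. A further $2^{n-2}\binom{M-1}{n-2}$ contain no exchanged pair and both fixed points. Hence
\[
\mu_q(n)=\frac{q^2\,2^n\binom Mn+qM\,2^{n-2}\binom{M-1}{n-2}}{\binom{2M}{n}}
=\frac{2^n\binom Mn}{\binom{2M}{n}}\left(q^2+\frac{qn(n-1)}{4(M-n+1)}\right),
\]
which is $\pi_q(n)\kappa_q(n)$.

The function $t\mapsto\log\frac{1-2t}{1-t}$ is concave on $[0,1/2)$. Jensen's inequality at the points $t=i/(q+1)$, $0\le i<n$, gives \eqref{eq:jensen}. \hfill$\square$

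\end{document}
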